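\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathrsfs,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\setlist[enumerate]{label={\bf(\roman*)}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ep}{\epsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\jx}{\langle x\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title[Low Froude Number Nanopterons]{Low Froude Number Nanopterons in Steady Free-Surface Flow over Obstacles of Arbitrary Size}
\author{Claude}
\date{Autonomous unpublished manuscript}
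\keywords{water waves, wave resistance, low-speed paradox, nanopteron, exponential asymptotics, drag-free flow}
\subjclass[2020]{Primary 76B15, 76B20; Secondary 35B25, 34M40}

\begin{abstract}
A slow stream of ideal fluid passing over an obstacle is expected to be flat far upstream and to carry a train of Stokes waves downstream. The known constructions of such flows require a small or slender obstacle. We construct them, at all sufficiently small Froude numbers $F$, over every bottom that is horizontal outside a bounded set, whatever its size or smoothness. The waves are exponentially small in $F^{-2}$. For every polygonal bottom we determine their asymptotics, confirming a formal prediction of Chapman and Vanden-Broeck. In particular, the waves behind a step do not vanish, while the flow over a rectangular block is exactly waveless at infinitely many ``antiresonance'' Froude numbers accumulating at $0$. The construction adapts Beale's nanopteron method in the form used by Faver for mass-in-mass lattices. The asymptotics come from a first-order differential equation in the complex plane.
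\end{abstract}

\maketitle

\section{Introduction}

\subsection{Flow over an obstacle}
Consider a two-dimensional stream of ideal fluid that moves steadily and irrotationally from left to right under gravity. Choose units in which its depth and speed far upstream are $1$, and put its undisturbed surface on the real axis of the complex $z$-plane. The remaining parameter is $\ep:=F^2$, the square of the upstream Froude number.

A \emph{bottom} is a simple curve $\Gamma\subset\{\im z<0\}$ made of a compact Jordan arc and two horizontal half-lines, one running to the left at depth $1$ and one running to the right at some depth $d>0$. The arc may be rough, may overhang, and may come close to the surface.

Let $\cS:=\{-1<\im w<0\}$ be the strip of values of the complex potential. A \emph{flow} over $\Gamma$ is a continuous injection $z\colon\overline{\cS}\to\C$ that is holomorphic in $\cS$, is $C^1$ up to $\R$, maps the lower edge of $\cS$ onto $\Gamma$ from left to right, and satisfies Bernoulli's law
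\begin{equation}\label{bernoulli}
\frac{\ep}{2|z'(x)|^2}+\im z(x)=\frac{\ep}{2},\qquad x\in\R.
\end{equation}
The free surface is $z(\R)$. A \emph{Stokes wave} is a solution over a horizontal line for which $z'$ is periodic. For $\ep<1$, the classical wave resistance problem asks for a flow that is uniform far upstream, and for the Stokes wave that it leaves downstream. Its linear theory goes back to Kelvin \cite{kelvin}.

\subsection{Reduction to the rigid lid}
At $\ep=0$, equation \eqref{bernoulli} says that the surface is flat, and the flow is that in a channel with a rigid lid. We intend to perturb from this flow. The perturbation is singular, because the Stokes waves have length of order $\ep$. Three lines of earlier work bear on the problem.

\begin{enumerate}
\item The existence theorems for subcritical flows perturb from a uniform stream. Beale \cite{beale1} treats a small surface pressure, Nalimov \cite{nalimov} and Mielke \cite{mielke} treat small localized perturbations of a channel, and Pagani and Pierotti \cite{pp} treat thin bodies. We know of no existence theorem that covers a general obstacle of fixed size.

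\item Ogilvie \cite{ogilvie} observed that the expansion of a flow past a fixed body in powers of $\ep$ contains no waves at any order. This is the ``low-speed paradox.'' Chapman and Vanden-Broeck \cite{cvb} used formal exponential asymptotics to predict the waves made by a corner in the bottom. Their method was applied to ship hulls in \cite{tcvb} and to ramps, bumps, and trenches in \cite{lmb}. These calculations take the existence of the flow for granted and do not estimate errors.

\item Flows over large obstacles have been computed numerically, for example in \cite{fs,kb}. Forbes \cite{forbes} found special symmetric obstacles whose downstream waves appear to vanish, and \cite{lmb} predicts such cancellations at low speed.
\end{enumerate}

\subsection{The rigid-lid profile}
Let $Z$ be the conformal map of $\cS$ onto the region between $\Gamma$ and $\R$ that fixes $0$ and $\pm\infty$. By Carath\'eodory's theorem and reflection, $Z$ extends to a continuous injection on $|\im w|\le1$, holomorphic inside. Put $h:=Z'$, which is positive on $\R$. Reflection in the variables $e^{\mp\pi w}$ gives
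\begin{equation}\label{ends}
Z(w)=h_\pm w+c_\pm+O(e^{-\pi|\re w|})\quad\text{as }\re w\to\pm\infty,
\end{equation}
where $h_-=1$, $h_+=d$, and $c_\pm\in\R$.

Short waves on this flow have phase $\zeta/\ep$, where
\[
\zeta(t):=\int_0^t h(w)^3\dd w.
\]
This is, up to normalization, the ``singulant'' of \cite{cvb}. It maps $\R$ onto $\R$, and we write $t(\zeta)$ for its inverse. Let $b$ be the supremum of those $b'$ for which $t$ continues to a holomorphic map of $\{-b'<\im\zeta<0\}$ into $\cS$.

We call $\Gamma$ \emph{polygonal} if it has finitely many straight sides and at least one corner. The angle of a corner, measured through the fluid, is $(1+\alpha)\pi$ with $0<|\alpha|<1$. The corner is \emph{protruding} if $\alpha>0$. Its preimage under $Z$ is its \emph{prevertex}. We prove the following in Appendix \ref{geometry proof}.

\begin{proposition}\label{geometry}
For every bottom, $0<b\le\min\{1,d^3\}$. If $\Gamma$ is polygonal, then the following also hold.
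\begin{enumerate}
\item The map $t$ extends continuously to the line $\im\zeta=-b$. The points $\zeta_j=s_j-ib$ of this line that are sent to prevertices form a finite, nonempty set, and the corresponding corners all protrude.
\item For some $\delta>0$, the map $t$ extends holomorphically, with $t'\ne0$, to the strip $-b-2\delta<\im\zeta<\delta$ slit vertically downward from each $\zeta_j$.
\end{enumerate}
\end{proposition}

We call these corners \emph{dominant}, denote their angles by $(1+\alpha_j)\pi$, and set
\[
\gamma_j:=\frac{6\alpha_j}{1+3\alpha_j}.
\]

\subsection{Nanopterons and the main results}
A nanopteron consists of a core and a periodic ripple that is small beyond all orders. Our flows are one-sided nanopterons. The first result follows from Theorems \ref{main precise} and \ref{ripple}.

\begin{theorem}\label{thm1}
Let $\Gamma$ be any bottom. There is $\ep_\star>0$ such that for every $\ep\in(0,\ep_\star)$ there are a flow $z_\ep$ over $\Gamma$ and a number $a_\ep\in\C$ with the following properties.
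\begin{enumerate}
\item The free surface is a graph with height and slope $O(\ep)$, and $z_\ep'\to1$ exponentially as $\re w\to-\infty$.
\item There is a Stokes wave $z_\ep^{\rm per}$ over the line $\im z=-d$ such that $z_\ep'-(z_\ep^{\rm per})'\to0$ exponentially as $\re w\to+\infty$. If $a_\ep=0$, it is a uniform stream. Otherwise its wavelength is $(2\pi+o(1))\ep/d^2$ and its maximal slope is $(1+o(1))|a_\ep|$.
\item For every $b'<b$, we have $a_\ep=O(e^{-b'/\ep})$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm2}
Let $\Gamma$ be polygonal. There are nonzero constants $C_j\in\C$, one for each dominant corner, and phases $\Theta_\ep\in\R$ such that, as $\ep\to0$,
\begin{equation}\label{asymptotics}
a_\ep=e^{i\Theta_\ep}e^{-b/\ep}\sum_j\big(C_j+o(1)\big)\ep^{-\gamma_j}e^{-is_j/\ep}.
\end{equation}
\begin{enumerate}
\item If $\Gamma$ has exactly one protruding corner, then $|a_\ep|\sim|C_1|\ep^{-\gamma_1}e^{-b/\ep}$. In particular, $z_\ep$ has waves for all small $\ep$.
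\item Suppose that $\Gamma$ is symmetric about the imaginary axis and has no protruding corner on that axis. Then there is $L>0$ such that every interval of length $L$ sufficiently far to the right contains a value of $1/\ep$ for which $a_\ep=0$ and the flow is symmetric. If there are exactly two protruding corners, these values include a sequence $1/\ep_n=(n\pi+\theta)/|s_1|+o(1)$ with $\theta$ constant.
\end{enumerate}
\end{theorem}

Part (i) covers steps, ramps, and triangular bumps. For a step or ramp, $b=\min\{1,d^3\}$. For a vertical step, $\gamma_1=6/5$, as predicted in \cite{cvb}. Part (ii) covers rectangular blocks and trenches of all proportions. These waveless flows exert no drag, by symmetry.

The proof of Theorem \ref{thm1} transfers the method of Faver's paper \cite{faver} on mass-in-mass lattices, which descends from Beale \cite{beale1,beale2}, Amick and Toland \cite{at}, and Hoffman and Wright \cite{hw}. There, a singular perturbation creates a high resonant frequency and hence a solvability condition. One adds an exact periodic solution to a refined core and lets the solvability condition select its amplitude. Here the resonant frequency varies along the flow, the linearization is nonlocal, and the ripple sits on one side only. The lattice constructions in \cite{faver,hw} exclude some values of the small parameter, and ours does not.

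For Theorem \ref{thm2} we read Bernoulli's law as a complex differential equation, an idea that goes back to Lewy \cite{lewy}. The use of an inner equation at a singularity is due to Kruskal and Segur \cite{ks}. The exponents $\gamma_j$ and the recursion \eqref{recursion} appear in the formal theory \cite{cvb,tcvb}. Baldom\'a, Guardia, and Pelinovsky \cite{bgp} prove a cancellation analogous to part (ii) for a fourth-order ordinary differential equation.

\subsection{Remarks on notation}
\begin{itemize}
\item Constants may depend on $\Gamma$ and on the integer $N$ fixed below, but not on $\ep$, which is always taken sufficiently small. We write $\jx=1+|x|$ and $\hat g(k)=\int ge^{-ikx}\dd x$.
\item A \emph{weight} is a function $\varpi>0$ with $\varpi(0)=1$ whose logarithm is $1$-Lipschitz. The space $H^m(\varpi)$ has norm $\|u\|_{m,\varpi}=\sum_{j\le m}\|\varpi\partial^ju\|_{L^2}$. When $\varpi=e^{q|x|}$, we write $H^m_q$ and $\|\cdot\|_{m,q}$. Constants do not depend on the weight.
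\item We use the cutoff $\vartheta(x):=(1+e^{-\pi x})^{-1}$.
\end{itemize}

\section{The Steady Wave Problem}

\subsection{The surface variables}
We seek flows as compositions of $Z$ with maps that preserve the lower edge of $\cS$. The condition on the bottom then holds automatically, and this is why the regularity of $\Gamma$ plays no role.

Let $\eta$ be real and the sum of an $H^2$ function and a bounded function with five bounded derivatives. Let $f=f[\eta]$ be the holomorphic function in $\cS$ with $\re f(0)=0$ whose imaginary part is bounded, equals $\eta$ on $\R$, and vanishes on the lower edge. On $\R$,
\[
f=\xi+i\eta,\qquad f'=G\eta+i\eta',\qquad \xi(x)=\int_0^xG\eta,
\]
where $G$ is the Fourier multiplier with symbol $\widetilde G(k)=k\coth k$. This symbol is holomorphic for $|\im k|<\pi$, so
\begin{equation}\label{G kernel}
Gu=K*(\pi^2-\partial^2)^2u,\qquad |K(x)|\le C_qe^{-q|x|}\ \text{ for all }q<\pi.
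\end{equation}
By reflection, $f'$ is bounded and holomorphic in $\cS_2:=\{-2<\im w<0\}$ and continuous on its closure. By the Phragm\'en--Lindel\"of principle, uniform, linear, and exponential bounds for $f'$ on $\R$ persist in $\cS_2$. If $\sup|f'|<1$, then $w\mapsto w+f(w)$ is injective and maps the lower edge of $\cS$ onto itself.

\subsection{A refined leading order limit}
Our linear estimates lose powers of $\ep$. As in \cite{faver,hw}, we compensate by improving the core, here with many terms of the low-speed expansion.

Let $\mathscr C$ be the class of functions that are holomorphic in $|\im w|<1$, are real on $\R$, and tend to $0$ on the left and to a constant on the right. We require the convergence to be $O(e^{-q|\re w|})$ for every $q<\pi$, uniformly on closed substrips. Then $\vartheta\in\mathscr C$, and $G$ preserves $\mathscr C$ by \eqref{G kernel}. For $\eta\in\mathscr C$, the function $f[\eta]$ is holomorphic in $-3<\im w<1$.

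The depth of the uniform stream downstream is the root $d_\ep=d+O(\ep)$ of
\begin{equation}\label{depth}
d_\ep-d+\frac\ep2(d_\ep^{-2}-1)=0.
\end{equation}
Put $\nu:=d_\ep^3/\ep$ and fix an integer $N\ge40$. The next lemma is proved in Appendix \ref{refined proof}.

\begin{lemma}\label{refined}
There are $\eta_1,\dots,\eta_N\in\mathscr C$ and real numbers $c_\ep=O(\ep^{N+1})$ such that the functions
\begin{gather*}
f_0:=f\Big[\sum_{n=1}^N\ep^n\eta_n+c_\ep\vartheta\Big],\qquad Y(w):=Z(w+f_0(w)),\\
B(s,y):=|Y'(s+iy)|^2\Big(1-\frac2\ep\im Y(s+iy)\Big),\qquad \mu(s):=-\frac12B_y(s,0)
\end{gather*}
have the following properties for $|y|\le1/4$. The estimates may be differentiated in $s$ and $y$.
\begin{enumerate}
\item $B(s,0)=1+O(\ep^Ne^{-3|s|})$.
\item Up to $O(e^{-3|s|})$, the pair $(Y',\ep B)$ equals $(1,\ep-2y)$ for $s\le0$ and $(d_\ep,\ep-2\ep\nu y)$ for $s\ge0$.
\item The function $\ep\mu$ is smooth in $(s,\ep)$ up to $\ep=0$. On $\R$, we have $\ep\mu=h^3+O(\ep)$ and $\mu=\ep^{-1}|Y'|^2\re Y'+O(\ep e^{-3|s|})$.
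\item If $\Gamma$ is symmetric about the imaginary axis, then $B$ is even in $s$.
\end{enumerate}
\end{lemma}

Let $f=f[\eta]$ with $\sup|f'|\le1/10$. Then $z(w)=Y(w+f(w))$ is a composition of injections, and it is a flow exactly when
\begin{equation}\label{main equation}
|1+f'|^{-2}=B(x+\xi,\eta)\quad\text{on }\R.
\end{equation}

\subsection{Linearizing at the refined limit}
Equation \eqref{main equation} is equivalent to
\begin{equation}\label{split}
2\cL\eta=n(\eta)+\cQ(\eta),
\end{equation}
where
\[
\cL:=G-\mu,\qquad n(\eta):=|1+f'|^{-2}-1+2\re f',\qquad \cQ(\eta):=1-2\mu\eta-B(x+\xi,\eta).
\]
Let $T$ be the real operator with symbol $i\tanh k$. The next proposition, proved in Appendix \ref{linear proof}, says that $\cL$ acts on positive frequencies like a first-order differential operator.

\begin{proposition}\label{linear}
The following hold for $\cL$, and also with $\mu$ replaced by the constant $\nu$.
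\begin{enumerate}
\item Let $\eta\in H^1(\varpi)$ be real and put $u=\eta-iT\eta$. Then $u'=i\mu u+\cR$, where
\[
\|\cR\|_{m,\varpi}\le C\big(\ep^{30}\|\eta\|_{0,\varpi}+\|\cL\eta\|_{m,\varpi}\big),\qquad m=0,1.
\]
\item Let $\varpi=e^{-qx}$ with $1/2\le|q|\le1$. For $m=0,1$, the operator $\cL\colon H^{m+1}(\varpi)\to H^m(\varpi)$ is invertible, and its inverse has norm $O(\ep^{-m-1})$.
\end{enumerate}
\end{proposition}

\subsection{The nanopteron strategy}
Part (ii) with $q>0$ solves the linear problem with decay upstream but allows growth downstream. Spaces of that kind are not closed under products. Nor can we demand decay at both ends: downstream $\cL$ tends to $G-\nu$, whose symbol vanishes at $\pm\kappa$, where
\[
\kappa\coth\kappa=\nu,\qquad \kappa=\nu+O(\nu e^{-\nu})=d^3/\ep+O(1).
\]
These zeros impose one complex solvability condition. We meet it with the complex amplitude of an exact Stokes wave, switched on by $\vartheta$.

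For later use, define
\begin{equation}\label{phase}
\Phi(x):=\int_0^x\mu,\qquad \Theta_\ep:=\int_0^\infty(\mu-\nu).
\end{equation}
Then $\Phi(x)=\kappa x+\Theta_\ep+o(1)$ for $\ep^{-2}\le x\le2\ep^{-2}$.

\section{Periodic Solutions}

By \eqref{depth}, the map $z^{\rm per}=d_\ep(w+i+f[\varphi])-id$ is a Stokes wave when $\varphi$ is a small periodic solution of
\begin{equation}\label{periodic}
2(G-\nu)\varphi=n(\varphi).
\end{equation}
The linearized equation is solved by $e_a(x):=\kappa^{-1}\re(ae^{i\kappa x})$ for $a\in\C$. Small Stokes waves are classical, but we need estimates that are uniform as $\ep\to0$. We prove these in Appendix \ref{periodic proof}.

\begin{theorem}\label{stokes}
There is $a_{\rm per}>0$, independent of $\ep$, such that for $|a|\le a_{\rm per}$ equation \eqref{periodic} has a periodic solution $\varphi_a=e_a+\psi_a$. It has frequency $\kappa(1+O(|a|))$, and $\sup|\varphi_a'|=|a|+O(|a|^2)$. For $0\le j\le5$, the function $\partial^j\varphi_a(x)$ is continuous in $(x,a,\ep)$, and
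\begin{equation}\label{stokes est}
|\partial^j\varphi_a|\le C\ep^{1-j}|a|,\qquad
|\partial^j(\psi_a-\psi_{\grave a})|\le C\ep^{-j}(|a|+|\grave a|)|a-\grave a|\jx.
\end{equation}
\end{theorem}

\section{The Nanopteron Problem}

\subsection{Beale's ansatz}
We look for a solution of \eqref{split} in the form
\begin{equation}\label{ansatz}
\eta=\vartheta\varphi_a+\rho,\qquad X:=(a,\rho)\in\C\times H^2_1,
\end{equation}
with $\rho$ real. Since $2(G-\nu)\psi_a=n(\varphi_a)$, equation \eqref{split} becomes
\begin{equation}\label{nano}
\cL\rho+\cL(\vartheta e_a)=\ell(X):=\tfrac12(\ell_1+\ell_2+\ell_3+\ell_4),
\end{equation}
where
\begin{align*}
\ell_1&:=\cQ(\eta), &\ell_2&:=2(\mu-\nu)\vartheta\psi_a-2[G,\vartheta]\psi_a,\\
\ell_3&:=n(\vartheta\varphi_a)-\vartheta n(\varphi_a), &\ell_4&:=n(\vartheta\varphi_a+\rho)-n(\vartheta\varphi_a).
\end{align*}
All four terms are localized, because $\varphi_a$ solves the downstream problem exactly.

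\subsection{The fixed point equations for $\rho$ and $a$}
The following is our counterpart of the splitting of $\cL f+a\chi=g$ in \cite[Section 4.4]{faver}. Write $\|X\|_q:=|a|+\|\rho\|_{2,q}$.

\begin{proposition}\label{AB}
Let $q\in\{1/2,1\}$. For each real $g\in H^1_q$ there is a unique $X=(\mathcal Ag,\mathcal Bg)\in\C\times H^2_q$ such that $\cL\rho+\cL(\vartheta e_a)=g$. Moreover, $\|X\|_q\le C\ep^{-4}\|g\|_{1,q}$.
\end{proposition}

\begin{proof}
Uniqueness follows from Proposition \ref{linear}(ii), since $\rho+\vartheta e_a\in H^2(e^{-qx})$.

For existence, let $\eta\in H^2(e^{-qx})$ solve $\cL\eta=g$. Then $(G-\nu)\eta=g_1:=g+(\mu-\nu)\eta$. Since $\mu-\nu=O(\ep^{-1}e^{-3x})$ for $x\ge0$, we have $\|g_1\|_{1,q}\le C\ep^{-2}\|g\|_{1,q}$. Let $\eta_+\in H^2(e^{qx})$ solve $(G-\nu)\eta_+=g_1$.

The functions $\eta$ and $\eta_+$ are the inverse Fourier integrals of $\hat g_1/(\widetilde G-\nu)$ along $\im k=-q$ and $\im k=q$, respectively. Between these lines, zeros of $\widetilde G-\nu$ have large real part, where $\widetilde G'=\pm1+o(1)$. Hence the only zeros are the simple ones at $\pm\kappa$. The residue theorem gives
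\[
\eta-\eta_+=e_a,\qquad a=\frac{2i\kappa\,\hat g_1(\kappa)}{\widetilde G'(\kappa)}.
\]
So $\rho:=\eta-\vartheta e_a=(1-\vartheta)\eta+\vartheta\eta_+$ belongs to $H^2_q$. The bound follows from Proposition \ref{linear}(ii) and the formula for $a$.
\end{proof}

Thus \eqref{nano} is equivalent to the fixed point problem
\begin{equation}\label{fp}
X=\mathcal N(X):=\big(\mathcal A\ell(X),\mathcal B\ell(X)\big).
\end{equation}

\subsection{Solution of the fixed point problem}
Let $\mathcal U:=\{\|X\|_1\le\ep^{N-5}\}$. Call a real function $\eta$ \emph{small} if
\[
\sup_{x\in\R}\big(\|\eta\|_{H^2(x,x+1)}+\|G\eta\|_{H^1(x,x+1)}\big)\le\ep^{30}.
\]
We prove the next lemma in Appendix \ref{nonlinear proof}.

\begin{lemma}\label{workhorse}
\begin{enumerate}
\item If $X,\grave X\in\mathcal U$, then the function \eqref{ansatz} is small, and
\[
\|\ell(X)\|_{1,1}\le C\ep^N,\qquad \|\ell(X)-\ell(\grave X)\|_{1,1/2}\le C\ep^{N-16}\|X-\grave X\|_{1/2}.
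\]
\item If $\Delta\in H^2(\varpi)$ is the difference of two small solutions of \eqref{main equation}, then $\|\cL\Delta\|_{1,\varpi}\le C\ep^{29}\|\Delta\|_{2,\varpi}$.
\end{enumerate}
\end{lemma}

The Lipschitz estimate needs the weaker norm because the frequency of $\varphi_a$ depends on $a$. We borrow this two-norm device from \cite{faver,jw}.

\begin{theorem}\label{main precise}
For all small $\ep$, problem \eqref{fp} has a unique solution $(a_\ep,\rho_\ep)\in\mathcal U$. The function $\eta_\ep=\vartheta\varphi_{a_\ep}+\rho_\ep$ is the only small solution of \eqref{main equation} in $H^2(e^{-x})$. It depends continuously on $\ep$ in $C^1_{\rm loc}(\R)$. The flow $z_\ep=Y(w+f[\eta_\ep](w))$ satisfies parts (i) and (ii) of Theorem \ref{thm1}.
\end{theorem}

\begin{proof}
The ball $\mathcal U$ is weakly compact, so it is complete in the norm $\|\cdot\|_{1/2}$. By Proposition \ref{AB} and Lemma \ref{workhorse}(i), $\mathcal N$ maps $\mathcal U$ to itself and contracts that norm. This gives the fixed point. The difference of two small solutions in $H^2(e^{-x})$ has norm at most $C\ep^{27}$ times itself, by Proposition \ref{linear}(ii) and Lemma \ref{workhorse}(ii). So it vanishes.

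Let $\ep_n\to\ep>0$. Along a subsequence, $a_{\ep_n}$ converges, and $\rho_{\ep_n}$ converges weakly in $H^2_1$ and strongly in $H^{7/4}$. Then $\rho_{\ep_n}$, $\rho_{\ep_n}'$, and $G\rho_{\ep_n}$ converge uniformly. By Theorem \ref{stokes} and \eqref{G kernel} we may pass to the limit in \eqref{main equation}. The limit lies in $\mathcal U$, so it is $(a_\ep,\rho_\ep)$. This proves continuity.

Finally, $z_\ep'=h+O(\ep)$ on $\R$, and \eqref{bernoulli} bounds the height of the surface. By \eqref{G kernel} and the Phragm\'en--Lindel\"of principle,
\begin{equation}\label{tails}
f[\eta_\ep]'=O(e^{\re w}),\qquad f[\eta_\ep]'-f[\varphi_{a_\ep}]'=O(e^{-\re w})\qquad\text{in }\cS_2.
\end{equation}
Together with \eqref{ends} and Theorem \ref{stokes}, this gives the behavior at both ends.
\end{proof}

\subsection{The size of the ripple}
So far we know only that $a_\ep=O(\ep^{N-5})$. In Appendix \ref{ripple proof} we show that the squared surface speed solves a first-order equation whose coefficients are holomorphic in the fluid. Solutions of this equation approach each other at the rate $1/\ep$ in the upward $\zeta$-direction. Starting deep in the fluid, we obtain a waveless approximate solution on the surface. It has a jump above each dominant corner, and $a_\ep$ is essentially the sum of the jumps.

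\begin{theorem}\label{ripple}
For every bottom and every $b'<b$, we have $a_\ep=O(e^{-b'/\ep})$. If the bottom is polygonal, then \eqref{asymptotics} holds with all $C_j\ne0$ and with $\Theta_\ep$ from \eqref{phase}.
\end{theorem}

Part (i) of Theorem \ref{thm2} follows, since a sole protruding corner is the only dominant one by Proposition \ref{geometry}.

\subsection{Flows at the antiresonance values of $\ep$}
We now prove part (ii) of Theorem \ref{thm2}. Formula \eqref{asymptotics} alone cannot make the complex number $a_\ep$ vanish. We use symmetry to replace it with a real number.

By Lemma \ref{refined}(iv), $\eta_\ep(-x)$ is also a small solution of \eqref{main equation}. Put
\[
\Delta(x):=\eta_\ep(x)-\eta_\ep(-x),\qquad u:=\Delta-iT\Delta,\qquad\varpi:=e^{-\ep^2|x|}.
\]
Then $u(0)=i\varsigma_\ep$, where $\varsigma_\ep:=-2(T\eta_\ep)(0)$ is real and continuous in $\ep$. By Proposition \ref{linear}(i) and Lemma \ref{workhorse}(ii),
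\[
u(x)=e^{i\Phi(x)}\Big(i\varsigma_\ep+\int_0^xe^{-i\Phi}\cR\Big),\qquad\|\cR\|_{1,\varpi}\le C\ep^{29}\|u\|_{2,\varpi}.
\]
Young's inequality gives $\|u\|_{0,\varpi}\le\ep^{-1}|\varsigma_\ep|+\ep^{-2}\|\cR\|_{0,\varpi}$. The equation $u'=i\mu u+\cR$ gives $\|u\|_{2,\varpi}\le C\ep^{-2}(\|u\|_{0,\varpi}+\|\cR\|_{1,\varpi})$. Therefore
\[
\|\cR\|_{1,\varpi}\le C\ep^{26}|\varsigma_\ep|.
\]
In particular, if $\varsigma_\ep=0$, then $\Delta=0$. In that case the flow is symmetric and $a_\ep=0$.

For $\ep^{-2}\le x\le2\ep^{-2}$, the same estimate gives
\[
\Delta(x)=\re\big(i\varsigma_\ep e^{i\Theta_\ep}e^{i\kappa x}\big)+o(|\varsigma_\ep|).
\]
On this interval we also have $\Delta=e_{a_\ep}+o(\ep|a_\ep|)+O(e^{-1/\ep^2})$, by \eqref{ansatz} and \eqref{stokes est}. Comparing the two sinusoids, we find
\[
i\kappa\varsigma_\ep=a_\ep e^{-i\Theta_\ep}+o(|a_\ep|)+O(\ep^{-1}e^{-1/\ep^2}).
\]
Let $\gamma=\max\gamma_j$. Then \eqref{asymptotics} implies
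\[
\ep^\gamma e^{b/\ep}\kappa\varsigma_\ep=\mathcal T(1/\ep)+o(1),\qquad\mathcal T(r):=-i\sum_{\gamma_j=\gamma}C_je^{-is_jr}.
\]

The function $\mathcal T$ is almost periodic and its imaginary part tends to $0$, so it is real. It is not identically zero, because the $s_j$ are distinct. By symmetry, $t(-\bar\zeta)=-\overline{t(\zeta)}$, so $s_j=0$ would put a protruding corner on the axis. Thus $\mathcal T$ has mean zero. It follows that for some $c,L>0$ it takes values above $c$ and below $-c$ in every interval of length $L$. The intermediate value theorem now produces the required zeros of $\varsigma_\ep$.

If there are exactly two protruding corners, then both are dominant, $s_2=-s_1$, and $\mathcal T$ is a sinusoid of frequency $|s_1|$. This gives the sequence $\ep_n$. \qed

\subsection{Additional questions and considerations}
Our uniqueness statement assumes no asymptotic behavior downstream, but it is local. In particular, Theorem \ref{thm2}(i) concerns the flows $z_\ep$ and does not exclude waveless flows far from the low-speed expansion. A uniqueness theorem in a neighborhood independent of $\ep$ would be desirable.

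We have not treated bodies detached from the bottom, infinite depth, or the surface-piercing hulls of \cite{tcvb}. For hulls, a stagnation point on the surface makes $\mu$ unbounded, and Proposition \ref{linear} would have to be replaced. Last, for curved bottoms we have only an upper bound on the waves.

\appendix

\section{The Rigid Lid and Its Refinement}

\subsection{Proof of Proposition \ref{geometry}}\label{geometry proof}
For large $\pm\re w$, the function $Z-h_\pm w$ is real on both edges of $\cS$. By reflection, \eqref{ends} holds on the ends of any horizontal strip, and there
\[
\zeta(t)=h_\pm^3t+\text{a real constant}+O(e^{-\pi|\re t|}).
\]
So $\zeta$ is invertible near each end and sends the lower edge there into the line $\im\zeta=-h_\pm^3$. Any continuation of $t$ agrees with these inverses for large $|\re\zeta|$. Since also $\zeta'>0$ on $\R$, we obtain $0<b\le\min\{1,d^3\}$.

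Now let $\Gamma$ be polygonal. By reflection, $h$ continues holomorphically and without zeros across each open side, and $\arg h$ is constant on that side. Hence $\zeta$ maps sides to straight segments. Near a prevertex $t_*$, the function $h$ is $(t-t_*)^\alpha$ times a nonvanishing holomorphic function. If $\alpha>-1/3$, it follows that
\begin{equation}\label{corner}
\zeta(t)-\zeta(t_*)=(t-t_*)^{1+3\alpha}\zeta_*(t),\qquad\zeta_*\text{ holomorphic and nonzero near }t_*.
\end{equation}

Give $\cS$ the metric $|h|^3|\mathrm dt|$. Its completion is $\overline{\cS}$ with the prevertices having $\alpha\le-1/3$ removed. The map $t$ preserves lengths of curves and its domain is convex. So it extends continuously to the line $\im\zeta=-b$, with values in this completion, and $\zeta(t(\zeta))=\zeta$ still holds. At a point $\zeta_0$ of the line there are three possibilities.
\begin{itemize}
\item If $t(\zeta_0)\in\cS$, then $t$ extends holomorphically near $\zeta_0$, with values in $\cS$.
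\item If $t(\zeta_0)$ lies on an open side, then $t$ again extends holomorphically. An upper half-disc at $\zeta_0$ lies on one side of the image segment, so that segment is horizontal. Thus $t$ maps nearby points of the line into the side.
\item If $t(\zeta_0)$ is a prevertex, then by \eqref{corner} a sector of opening $(1+3\alpha)\pi$ contains a half-disc. Hence $\alpha>0$. Moreover, $t$ is a holomorphic function of $(\zeta-\zeta_0)^{1/(1+3\alpha)}$, and it extends to a slit disc.
\end{itemize}

The third case occurs at most once for each prevertex. Suppose that it never occurs. Then the set of points of the line sent to the lower edge is both open and closed. It is not the whole line, for otherwise $t$ would sweep out the lower edge and meet a prevertex. So it is empty. Then $b<\min\{1,d^3\}$, and by compactness $t$ maps a wider strip into $\cS$. This contradicts the definition of $b$ and proves (i). Patching the local extensions with those at the ends proves (ii).

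For a step or ramp, the protruding corner ends the shallower half-line, and so $b=\min\{1,d^3\}$. \qed

\subsection{Proof of Lemma \ref{refined}}\label{refined proof}
Let $\mathscr R(x,\ep):=\im Y+\frac\ep2(|Y'|^{-2}-1)$ and write $f[\eta_j]=\xi_j+i\eta_j$ on $\R$. The coefficient of $\ep^n$ in the Taylor expansion of $\mathscr R$ is $h\eta_n-R_n$. Here $R_n$ is a polynomial in $h^{\pm1}$, the derivatives of $h$, and $\xi_j,\eta_j,\xi_j',\eta_j'$ for $j<n$. The $\xi_j$ grow at most linearly, and each undifferentiated $\xi_j$ is accompanied by a derivative of $h$. So $R_n\in\mathscr C$ by induction, and we set $\eta_n=R_n/h$.

Letting $x\to+\infty$ shows that $d(1+\sum\ep^n\eta_n(+\infty))$ solves \eqref{depth} up to $O(\ep^{N+1})$. Hence
\[
c_\ep:=d_\ep/d-1-\sum_{n=1}^N\ep^n\eta_n(+\infty)
\]
is analytic in $\ep$ and is $O(\ep^{N+1})$.

By \eqref{ends}, in $|\im w|\le1/2$ the map $Y$ equals $w$ on the left and $d_\ep(w+i)-id$ on the right, up to a real constant and an error $O(e^{-3|\re w|})$. Derivatives of the error in $\ep$ obey the same bound, since they only produce polynomial factors and $3<\pi$. Cauchy's estimates control derivatives in $w$. This gives (ii).

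Both limiting maps satisfy \eqref{bernoulli} exactly, so $\partial_\ep^{N+1}\mathscr R=O(e^{-3|x|})$. Taylor's theorem gives $\mathscr R=O(\ep^{N+1}e^{-3|x|})$. Part (i) follows, since $B(x,0)-1=-2\ep^{-1}|Y'|^2\mathscr R$.

For (iii), compute
\[
\mu=\ep^{-1}|Y'|^2\re Y'+B(s,0)\im(Y''/Y'),
\]
and note that $\im(Y''/Y')$ vanishes on $\R$ at $\ep=0$. For (iv), we have $Z(-\bar w)=-\overline{Z(w)}$. Then every $\eta_n$ is even, $c_\ep=0$, and $Y$ has the same symmetry as $Z$. \qed

\section{Proof of Proposition \ref{linear}}\label{linear proof}

We use only that $\ep\mu$ is real, is bounded above and below by positive constants, and has uniformly bounded derivatives of each order.

Comparing symbols, we find
\[
TG=\partial,\qquad G=J-T\partial,
\]
where $J$ has symbol $2k/\sinh2k$. The kernel of $J$ is $\frac\pi8\sech^2(\pi x/4)$, and that of $T$ is the principal value of $-1/(2\sinh(\pi x/2))$. Every weight satisfies $|\varpi(x)/\varpi(y)-1|\le|x-y|e^{|x-y|}$. So the kernel of $\varpi T\varpi^{-1}-T$ is bounded by an integrable function of $x-y$. It follows that $T$ and $J$ are bounded on $H^m(\varpi)$, and that $G$ is bounded from $H^{m+1}(\varpi)$ to $H^m(\varpi)$.

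Let $g=\cL\eta$. Then $\eta'=T(\mu\eta+g)$ and $(T\eta)'=J\eta-\mu\eta-g$. Hence $u'=i\mu u+\cR$ with
\[
\cR=[T,\mu]\eta-iJ\eta+(T+i)g.
\]
Call an operator $R$ \emph{regular} if its kernel $R(x,y)$ is smooth and each derivative is $O(e^{-3|x-y|/2})$, uniformly in $\ep$. Such operators map $H^0(\varpi)$ boundedly to $H^1(\varpi)$. Both $J$ and $\ep[T,\mu]$ are regular. If $R$ is regular, then substituting $\eta=\mu^{-1}(G\eta-g)$ gives
\[
R\eta=\ep R_1\eta-R(\mu^{-1}g),\qquad R_1(x,\cdot):=G\big[R(x,\cdot)/(\ep\mu)\big],
\]
and $R_1$ is regular by \eqref{G kernel}. Iterating, we obtain
\[
\|R\eta\|_{1,\varpi}\le C\ep^{31}\|\eta\|_{0,\varpi}+C\ep\|g\|_{0,\varpi}.
\]
This proves (i).

Now let $\varpi=e^{-qx}$. Integrating the derivative of $\varpi^2|u|^2$ gives
\[
q\|u\|_{0,\varpi}^2=\re\int\varpi^2\bar u\,\cR.
\]
Since $|\eta|\le|u|$, part (i) yields $\|u\|_{0,\varpi}\le C\|g\|_{0,\varpi}$. Thus the closed operator $e^{-qx}\cL e^{qx}$ on $L^2$, with domain $H^1$, is bounded below. Its adjoint is the same operator with $-q$ in place of $q$, so it too is bounded below. Therefore both are bijective. The equation $u'=i\mu u+\cR$ bounds each further derivative at the cost of a factor $\ep^{-1}$. This proves (ii). \qed

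\section{Construction of Periodic Solutions}\label{periodic proof}

We prove Theorem \ref{stokes} by a uniform version of the argument of Crandall and Rabinowitz \cite{cr}. Put $\varphi(x)=\kappa^{-1}U(\kappa(1+\tau)x)$, with $U$ even and $2\pi$-periodic. Then \eqref{periodic} reads
\[
\big[(1+G_\tau U)^2+(1+\tau)^2(U')^2\big]^{-1}-1+2\coth(\kappa)U=0,
\]
where $G_\tau$ multiplies the $j$th Fourier mode by $\kappa^{-1}\widetilde G(j\kappa(1+\tau))$.

Substitute $U=r(\cos+v)$, with $v\in H^8_{\rm per}$ even and orthogonal to $\cos$, and divide by $r$. We obtain a map of $(v,\tau,r)$ into the even functions of $H^7_{\rm per}$ that vanishes at the origin. It is continuous in $\ep$, and it is holomorphic and uniformly bounded on a complex ball independent of $\ep$. Its derivative in $(v,\tau)$ at the origin is
\[
(v,\tau)\mapsto-2(G_0-\coth\kappa)v-2\tau\widetilde G'(\kappa)\cos.
\]
As $\ep\to0$, we have $\widetilde G'(\kappa)\to1$, and the symbol of $G_0-\coth\kappa$ tends uniformly to $|j|-1$. So this derivative has a uniformly bounded inverse.

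The implicit function theorem gives solutions $v_r,\tau_r=O(r)$. They are holomorphic in $r$ on a fixed disc, real for real $r$, and continuous in $\ep$. For $a=re^{i\theta}$ with $r\ge0$, set
\[
\varphi_a(x):=\kappa^{-1}r\,(\cos+v_r)\big(\kappa(1+\tau_r)x+\theta\big).
\]
Direct differentiation gives
\[
|\partial_r\partial_x^j\psi_a|+r^{-1}|\partial_\theta\partial_x^j\psi_a|\le C\kappa^jr\jx,\qquad j\le5.
\]
This bounds the gradient of $\partial_x^j\psi_a$ in $a$ and proves the second estimate in \eqref{stokes est}. The other claims are read off from the formula. \qed

\section{Proof of Lemma \ref{workhorse}}\label{nonlinear proof}

\subsection{Preliminary bounds}
Suppose that $|\partial^ju|\le\jx^m$ for $j\le5$, where $m$ is $0$ or $1$. By \eqref{G kernel}, the functions $Gu$ and $G(\vartheta u)$ and their first derivatives are $O(\jx^m)$. Moreover,
\begin{equation}\label{commutator}
|[G,\vartheta]u|+|\partial[G,\vartheta]u|\le Ce^{-3|x|}.
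\end{equation}
Indeed, for $x\le0$ both terms of the commutator obey this bound, and for $x\ge0$ we write $[G,\vartheta]=-[G,1-\vartheta]$.

Combine these bounds with \eqref{stokes est}. In the norm of $H^1(x,x+1)$, the functions $\eta$, $f'$, and $\xi/\jx$ are $O(\ep^{-5}\|X\|_1)$. In the same norm, the differences of $\eta$, $f'$, and $\xi$ for $X$ and $\grave X$ are $O(\ep^{-5}\jx^2\|X-\grave X\|_{1/2})$. The first estimate in \eqref{stokes est} in fact bounds $\eta$ and $f'$ by $C\ep^{N-9}$, so $\eta$ is small. In particular, $|\xi|\le|x|/10$.

\subsection{Proof of part (i)}
By Taylor's theorem,
\begin{equation}\label{Q taylor}
\cQ(\eta)=1-B(x,0)-B_s(x,0)\xi-\int_0^1(1-\sigma)D^2B(x+\sigma\xi,\sigma\eta)[(\xi,\eta),(\xi,\eta)]\dd\sigma.
\end{equation}
By Lemma \ref{refined}, $1-B(x,0)$ and $B_s(x,0)$ are $O(\ep^Ne^{-3|x|})$. At the points that occur in the integral, the derivatives of $B$ of order at least two are $O(\ep^{-1}e^{-5|x|/2})$.

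The term $\ell_2$ is controlled by \eqref{stokes est}, \eqref{commutator}, and the bound $(\mu-\nu)\vartheta=O(\ep^{-1}e^{-3|x|})$.

Write $n(\eta)=\mathsf n(f')$, where $\mathsf n$ is smooth and vanishes to second order at $0$. Let $g=f[\varphi_a]'$. Then $f[\vartheta\varphi_a]'=\vartheta g+g_1$, where $g_1=[G,\vartheta]\varphi_a+i\vartheta'\varphi_a$, and
\[
\ell_3=\big[\mathsf n(\vartheta g+g_1)-\mathsf n(\vartheta g)\big]+\vartheta(1-\vartheta)\mathsf n_1(\vartheta,g).
\]
Here $\mathsf n_1$ is smooth and vanishes to second order in $g$.

So each of $\ell_1,\ell_2,\ell_3$ carries a factor $e^{-5|x|/2}$, which absorbs the weight and all powers of $\jx$. Apart from the terms of size $\ep^N$ in \eqref{Q taylor}, each is quadratic, with coefficient $O(\ep^{-1})$, in the quantities bounded above. Therefore, for $j=1,2,3$,
\begin{align*}
\|\ell_j(X)\|_{1,1}&\le C\big(\ep^N+\ep^{-11}\|X\|_1^2\big),\\
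\|\ell_j(X)-\ell_j(\grave X)\|_{1,1/2}&\le C\ep^{-11}\big(\ep^N+\|X\|_1+\|\grave X\|_1\big)\|X-\grave X\|_{1/2}.
\end{align*}

Finally,
\[
\ell_4=\int_0^1D\mathsf n\big(f[\vartheta\varphi_a]'+\sigma f[\rho]'\big)f[\rho]'\dd\sigma,
\]
and $\|f[\rho]'\|_{1,q}\le C\|\rho\|_{2,q}$. Since $H^1(x,x+1)$ is an algebra, $\ell_4$ obeys the same two estimates. The only term that needs the change of weight comes from varying $a$, and for it we use $\|\jx f[\rho]'\|_{1,1/2}\le C\|\rho\|_{2,1}$. Inserting $\|X\|_1,\|\grave X\|_1\le\ep^{N-5}$ proves (i).

\subsection{Proof of part (ii)}
Subtract the two copies of \eqref{split}. Smallness gives
\[
\|n(\eta)-n(\grave\eta)\|_{1,\varpi}\le C\ep^{30}\|\Delta\|_{2,\varpi}.
\]
By \eqref{Q taylor}, $\cQ(\eta)-\cQ(\grave\eta)$ is a linear combination of $\Delta$ and $\xi-\grave\xi$. The coefficients and their derivatives are $O(\ep^{29}\jx^2e^{-5|x|/2})$. Since $e^{-|x|}\le\varpi\le e^{|x|}$, we have
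\[
\varpi|\xi-\grave\xi|\le Ce^{2|x|}\|G\Delta\|_{0,\varpi}.
\]
Together with $(\xi-\grave\xi)'=G\Delta$, this proves (ii). \qed

\section{Proof of Theorem \ref{ripple}}\label{ripple proof}

We drop the subscript from $z_\ep$ and $a_\ep$ and write $f=f[\eta_\ep]$. A quantity is \emph{negligible} if it is $O(e^{-c/\ep^2})$ for some $c>0$.

\subsection{Bernoulli's law as a differential equation}
We have $z=Z\circ\omega$, where $\omega=(\mathrm{id}+f_0)\circ(\mathrm{id}+f)$. The map $\omega$ preserves the line $\im w=-1$, is holomorphic in $\cS_2$, and satisfies $\omega'=1+O(\ep)$. Its image is the region between the curve $\omega(\R)$ and the mirror image of that curve in the line. On this region define $M(\omega(w)):=\omega'(w)^{-2}$. Then $M=1+O(\ep)$. On bounded sets,
\begin{equation}\label{M}
M=1+\ep M_1+O(\ep^2),\qquad M_1:=-2f[\eta_1]'.
\end{equation}
Note that $M$ is holomorphic at the prevertices. All corner singularities are carried by $h$, which does not depend on $\ep$.

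In the $\zeta$-plane the free surface is the curve $\cF\colon x\mapsto\zeta(\omega(x))$. It is a $C^1$ graph over $\R$ with height and slope $O(\ep)$. We work in the region between $\cF$ and a line $\im\zeta=-b'$, in one of two settings.
\begin{itemize}
\item For a general bottom, $0<b'<b$.
\item For a polygon, $b'=b+\delta$, and the slits of Proposition \ref{geometry} are removed. We take $\delta<b$ so small that the intervals $[s_j-\delta,s_j+\delta]$ are disjoint, $\im t>-5/4$, and $\im t$ is negative and bounded away from $0$ when $\im\zeta$ is.
\end{itemize}
In both settings $t$ maps this region into $\omega(\cS_2)$. We regard $M$, $M_1$, and $h=(t')^{-1/3}$ as functions of $\zeta$, and we put $\lambda:=h_\zeta/h$. The function $\lambda$ decays exponentially at both ends and is bounded away from the points $\zeta_j$.

On the surface, \eqref{bernoulli} says that $P:=|z'|^{-2}$ equals $1+i(z-\bar z)/\ep$. So $P$ is $C^1$, and $\mathrm dP/\mathrm dz=i\ep^{-1}(1-\overline{z'}/z')$. Put $p:=h^2P=1+O(\ep)$. Since $\mathrm d\zeta=h^2\mathrm dz$ and $\overline{z'}/z'=M/p$, we obtain, along $\cF$,
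\begin{equation}\label{abel}
\frac{\mathrm dp}{\mathrm d\zeta}=V(\zeta,p):=\frac i\ep\Big(1-\frac Mp\Big)+2\lambda p.
\end{equation}

The linearization of \eqref{abel} along $\cF$ can be integrated explicitly. We have
\[
V_p(\zeta,p)\dd\zeta=i\ep^{-1}|z'|^2\overline{z'}\dd x+2\dd\log h,
\]
and differentiating \eqref{bernoulli} gives $\ep^{-1}|z'|^2\im z'=(\log|z'|)'$. Hence the linearized equation has the solution
\begin{equation}\label{E}
E(x):=h(\omega(x))^2|z'(x)|\exp\Big(\frac i\ep\int_0^x|z'|^2\re z'\Big)=\big(h(x)^3+o(1)\big)e^{i\Phi(x)}.
\end{equation}
In this formula $h=Z'$ has its original argument. The last equality holds uniformly for $|x|\le\ep^{-2}$, by Lemma \ref{refined}(iii) and the bound $z'=Y'+O(\ep^{30})$.

\subsection{A waveless comparison function}
For any solution of \eqref{abel}, its difference $v$ from $1$ satisfies
\begin{equation}\label{v}
v_\zeta=\frac i\ep v+\frac i\ep\,\frac{1-M-v^2}{1+v}+2\lambda(1+v).
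\end{equation}
Call a segment \emph{rising} if its direction is within $\pi/4$ of the upward vertical. Along a rising segment with arclength $\sigma$, as long as $|v|\le1/10$,
\[
\frac{\mathrm d|v|}{\mathrm d\sigma}\le-\frac{|v|}{2\ep}+C(1+|\lambda|).
\]
So the solution that starts from $v=0$ exists on the whole segment and satisfies
\begin{equation}\label{rising}
|v|\le C\ep\sup(1+|\lambda|),
\end{equation}
provided that the right side is less than $1/10$.

Write $\zeta=s+iy$. Define $\tilde p$ by solving \eqref{abel} up each vertical line, starting from $\tilde p=1$ at $y=-b'$. For a polygon we do this only where all $|s-s_j|\ge\delta$. Then $\tilde p=1+O(\ep)$ and $\tilde p_y=iV(\zeta,\tilde p)$.

The function $\tilde p$ need not be holomorphic, but it nearly is. Since $V$ is holomorphic, the defect $\mathcal E:=\tilde p_s-V(\zeta,\tilde p)$ satisfies
\[
\mathcal E_y=iV_p(\zeta,\tilde p)\mathcal E=\big(-\ep^{-1}+O(1)\big)\mathcal E.
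\]
At $y=-b'$ it equals $-V(\zeta,1)=O(1)$. So $\tilde p$ is $C^1$ up to $\cF$, and $\mathcal E=O(e^{-b'/\ep})$ there. Let $\cD(x):=p-\tilde p$ on $\cF$. By \eqref{E},
\begin{equation}\label{transport}
(\cD/E)'=O\big(\ep^{-1}|\cD|^2+e^{-b'/\ep}\big).
\end{equation}

\begin{lemma}\label{endpoints}
Let $x_+=\ep^{-2}$. Then
\[
\cD(-x_+)=O(e^{-b'/\ep}),\qquad\cD(x_+)=-ae^{i\kappa x_+}+O\big(\ep|a|+e^{-b'/\ep}\big).
\]
\end{lemma}

\begin{proof}
On the vertical segments below the surface points $\pm x_+$, the coefficient $\lambda$ is negligible. Thus, up to a negligible term,
\begin{equation}\label{vertical}
\tilde p_y=-\frac{\tilde p-M}{\ep\tilde p}.
\end{equation}
On the left segment $M-1$ is negligible by \eqref{tails}, and so is $p-1$ at its top. This gives the first claim.

For the right segment, put $M_+=(d/d_\ep)^2=1+O(\ep)$. Up to negligible terms, $M=M_+(1+f')^{-2}$ on the segment and $p=M_+|1+f'|^{-2}$ at its top. We compute
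\[
f[e_a]'=\frac{\bar ae^{-i\kappa(w+i)}+ae^{i\kappa(w+i)}}{2\sinh\kappa},
\]
and \eqref{stokes est} gives $f[\psi_a]'=O(\ep^{-4}|a|^2(1+|w|))$. On the segment $\im w\ge-3/2$. So \eqref{tails} yields $f'=\bar ae^{-i\kappa w}+O(\ep|a|)$ there, up to a negligible term.

At distance $\sigma$ below the top, $\kappa w=\kappa x_+-i\sigma/\ep+O(\sigma)$. With $A:=ae^{i\kappa x_+}$, we therefore have
\[
p-M_+=-A-\bar A,\qquad M-M_+=-2\bar Ae^{-\sigma/\ep},
\]
up to $O(\ep|a|)$ and negligible terms. View \eqref{vertical} as a linear equation for $\tilde p-M_+$, with coefficient $1/(\ep\tilde p)=1/\ep+O(1)$. At the top, Duhamel's formula gives
\[
\tilde p-M_+=-\frac{2\bar A}\ep\int_0^\infty e^{-2\sigma/\ep}\dd\sigma+O\big(\ep|a|+e^{-b'/\ep}\big).
\]
The leading term is $-\bar A$. Subtracting proves the second claim.
\end{proof}

For a general bottom, integrate \eqref{transport} from $-x_+$ to $x_+$. A continuity argument absorbs the quadratic term and gives $\cD=O(\ep^{-2}e^{-b'/\ep})$. By Lemma \ref{endpoints}, $a$ obeys the same bound. Since $b'<b$ was arbitrary, the first statement of Theorem \ref{ripple} follows.

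From now on $\Gamma$ is polygonal.

\subsection{The inner equation}
Fix a dominant corner and put $\beta:=\gamma_j/3>0$. By \eqref{corner}, as $\zeta\to\zeta_j$ in the slit disc,
\begin{equation}\label{local}
h^6\sim c\,(\zeta-\zeta_j)^{\gamma_j},\qquad2\lambda\sim\frac\beta{\zeta-\zeta_j},\qquad|\lambda_\zeta|+|(M_1)_\zeta|\le\frac C{|\zeta-\zeta_j|^2},
\end{equation}
with $c\ne0$. In the variable $\tau$ given by $\zeta=\zeta_j+i\ep\tau$, equation \eqref{abel} tends to
\begin{equation}\label{inner}
\mathsf p_\tau=\frac1{\mathsf p}-1+\frac\beta\tau\mathsf p.
\end{equation}
Let $n_-=e^{3\pi i/4}$ and $n_+=e^{-3\pi i/4}$. Let $\mathcal W^\pm$ be the set of $\tau$ for which the ray $\tau+n_\pm[0,\infty)$ misses the closed disc of radius $R$ about $0$.

\begin{lemma}\label{inner lemma}
Let $R$ be large. Equation \eqref{inner} has holomorphic solutions $\mathsf p^\pm$ on $\mathcal W^\pm$ with $|\mathsf p^\pm-1|\le1/10$. On each of the rays above, $\mathsf p^\pm$ is the only solution with this bound. For real $\tau\ge3R$, we have $\mathsf p^-(\tau)\ne\mathsf p^+(\tau)$.
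\end{lemma}

\begin{proof}
For $v=\mathsf p-1$ bounded by $1/10$ on such a ray, \eqref{inner} is equivalent to
\[
v(\tau)=-n_\pm\int_0^\infty e^{\sigma n_\pm}\Big[\frac{v^2}{1+v}+\frac\beta\tau(1+v)\Big](\tau+\sigma n_\pm)\dd\sigma.
\]
The kernel has $L^1$-norm $\sqrt2$. For large $R$ the right side is a contraction of the ball $\sup|v|\le1/10$, both for continuous functions on one ray and for holomorphic functions on $\mathcal W^\pm$. This gives existence and uniqueness.

The set $\mathcal W^-\cap\mathcal W^+$ has two components. One contains $[3R,\infty)$. The other contains the half-plane $\re\tau<-R$, where $\mathsf p^-=\mathsf p^+$ by uniqueness on rays. Suppose that the two solutions also agree at a point of $[3R,\infty)$. Then they agree on both components. So they define a bounded, single-valued holomorphic solution near infinity, with a convergent expansion $\sum_{m\ge0}\mathsf p_m\tau^{-m}$.

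Write \eqref{inner} as $\mathsf p=1+\beta\mathsf p^2/\tau-(\mathsf p^2)_\tau/2$. Then $\mathsf p_0=1$ and
\begin{equation}\label{recursion}
\mathsf p_{m+1}=\Big(\beta+\frac m2\Big)\sum_{l=0}^m\mathsf p_l\mathsf p_{m-l}.
\end{equation}
Since $\beta>0$, all the coefficients are positive, and $\mathsf p_{m+1}\ge m\mathsf p_m$. So the series diverges, which is a contradiction.
\end{proof}

\subsection{The jump above a corner}
Let $p_j^\pm$ be the solution of \eqref{abel} that equals $1$ at the base point $\zeta_j\pm\delta-i\delta$. We consider it on the region that lies between $s=s_j$ and $s=s_j\pm\delta$, below $\cF$, and above the segment from the base point to $\zeta_j+3iR\ep$.

Each point of this region is joined to the base point by a rising segment whose distance $r_0$ from $\zeta_j$ is at least $2R\ep$. If $R$ is large, then \eqref{rising} and \eqref{local} show that $p_j^\pm$ exists throughout the region, and that
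\[
|p_j^\pm-1|\le C\ep/r_0<1/10
\]
on each such segment. It is holomorphic inside the region and solves \eqref{abel} up to the boundary.

Fix a real $\tau\ge3R$. In the inner variable, the segment ending at $\zeta_j+i\ep\tau$ tends to the ray $\tau+n_\pm[0,\infty)$. By the Arzel\`a--Ascoli theorem and the uniqueness in Lemma \ref{inner lemma},
\begin{equation}\label{inner limit}
p_j^\pm(\zeta_j+i\ep\tau)\to\mathsf p^\pm(\tau)\quad\text{as }\ep\to0.
\end{equation}

We need a finer estimate at the points $\zeta_j+ir$ with $r\ge3R\ep$. The segment ending at such a point has $r_0\ge cr$. Put $\tilde v:=p_j^\pm-1-\ep M_1-2i\ep\lambda$. By \eqref{M}, \eqref{v}, and \eqref{local},
\[
\tilde v_\zeta=\frac i\ep\tilde v+O(\ep/r^2)
\]
along the segment. The segment has length at least $\delta$, so the initial value of $\tilde v$ contributes an exponentially small amount. Hence $\tilde v=O(\ep^2/r^2)$ at $\zeta_j+ir$.

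On this vertical line the difference $\Delta_j:=p_j^--p_j^+$ therefore satisfies
\[
(\Delta_j)_\zeta=\Big(\frac{iM}{\ep p_j^-p_j^+}+2\lambda\Big)\Delta_j=\Big(\frac i\ep-iM_1+6\lambda+O(\ep/r^2)\Big)\Delta_j.
\]
Let $\zeta_j^*=\zeta(\omega(x_j))$ be the point of $\cF$ above $\zeta_j$. Integrate from $\zeta_j+i\ep\tau$ to $\zeta_j^*$, and use $\exp\int6\lambda=h^6$, \eqref{local}, and \eqref{inner limit}. For fixed $\tau$, we find
\[
\ep^{\gamma_j}e^{-i(\zeta_j^*-\zeta_j)/\ep}\Delta_j(\zeta_j^*)=\big(c_j+o(1)\big)\tau^{-\gamma_j}e^\tau\big(\mathsf p^-(\tau)-\mathsf p^+(\tau)\big)e^{O(1/\tau)}.
\]
Here $c_j\ne0$ does not depend on $\tau$, and the term $O(1/\tau)$ is uniform in $\ep$.

The left side does not depend on $\tau$. By Lemma \ref{inner lemma}, it stays bounded and bounded away from zero as $\ep\to0$. The ratio of any two of its limit points is $e^{O(1/\tau)}$ for every $\tau$. So it converges to a nonzero limit.

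Next, $x_j\to t(s_j)$, and on bounded sets
\[
\zeta(\omega(x))=\zeta(x)+\ep h(x)^3f[\eta_1](x)+O(\ep^2).
\]
By Lemma \ref{refined}(iii), $\Phi-\zeta/\ep$ converges locally uniformly on $\R$. Hence $\zeta_j^*/\ep-\Phi(x_j)$ converges. Using \eqref{E}, we conclude that
\begin{equation}\label{jump}
\frac{\Delta_j(\zeta_j^*)}{E(x_j)}=\big(C_j'+o(1)\big)\ep^{-\gamma_j}e^{-b/\ep}e^{-is_j/\ep},\qquad C_j'\ne0.
\end{equation}

\subsection{Summing the jumps}
Complete the definition of $\tilde p$ on $\cF$ by setting $\tilde p=p_j^-$ for $s_j-\delta\le s<s_j$ and $\tilde p=p_j^+$ for $s_j<s\le s_j+\delta$. The base points lie on the line $y=-b'$, so $\tilde p$ is continuous at $s_j\pm\delta$. On the new pieces it solves \eqref{abel} exactly. Thus \eqref{transport} holds except at the points $x_j$, where $\cD$ jumps by $\Delta_j(\zeta_j^*)$.

As before, a continuity argument gives $\cD=O(\ep^{-2}e^{-b/\ep})$ on $[-x_+,x_+]$; here we use $\gamma_j<2$. Since $b'<2b$, the quadratic term in \eqref{transport} is $O(e^{-b'/\ep})$. Therefore
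\[
\frac{\cD(x_+)}{E(x_+)}=\sum_j\frac{\Delta_j(\zeta_j^*)}{E(x_j)}+O\big(\ep^{-2}e^{-b'/\ep}\big).
\]
By \eqref{phase} and \eqref{E}, we have $E(x_+)=(d^3+o(1))e^{i\kappa x_+}e^{i\Theta_\ep}$. Lemma \ref{endpoints} and \eqref{jump} now give \eqref{asymptotics} with $C_j=-d^3C_j'$. \qed

\end{document}
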